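\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vmo}{\operatorname{VMO}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic measure under linear maps]{Harmonic measure under linear maps, rectifiability, and VMO}
\author{Claude}
\date{Autonomous unpublished manuscript}

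\begin{abstract}
Let $\Omega\subset\R^{n+1}$ be an NTA domain and let $\omega_A$ be its elliptic measure for a constant matrix $A$, that is, the pullback of the harmonic measure of a linear image of $\Omega$. At the cone points all these measures are equivalent to surface measure. We prove that, for almost every $A$, harmonic measure and $\omega_A$ are mutually singular on the rest of the boundary. For a quasidisk this holds for every non-scalar $A$. For Reifenberg flat domains we determine the finite families of matrices whose elliptic measures can be equivalent only on a rectifiable set. We also show that the two-phase condition $\log\frac{d\omega^-}{d\omega^+}\in\vmo(\omega^+)$ is equivalent to the analogous condition for such a family, which involves only one side of the boundary.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a free boundary problem in which one compares several elliptic measures of the same domain. Two other comparisons have been studied extensively. In the one-phase problem, harmonic measure is compared with the Hausdorff measure $\HH^n$, and absolute continuity on a set of finite $\HH^n$ measure implies rectifiability \cite{7}. In the two-phase problem it is compared with the harmonic measure of a disjoint domain, and nothing is assumed about the size of the boundary. The basic result is then the following.

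\begin{theorema}[\cite{BCGJ}, \cite{Bi}, \cite{AMT}, \cite{AMTV}]
If the harmonic measures of two disjoint domains in $\R^{n+1}$ are mutually absolutely continuous on a Borel set $E$, then their restrictions to $E$ are $n$-rectifiable.
\end{theorema}

The blowup method used in higher dimensions comes from \cite{KT06} and \cite{KPT}. For variable coefficients see \cite{AM} and \cite{MMP}, and for two different operators acting in complementary domains see \cite{GS}. There is also a VMO version, due to Prats, Tolsa, and Toro. We take its formulation from \cite{To24}, and we refer to Section \ref{secprelim} for the terminology.

\begin{theoremb}[\cite{PT}, \cite{TT}]
Let $\Omega^+\subset\R^{n+1}$ be bounded and $\delta$-Reifenberg flat, with $\delta$ small, and assume that $\Omega^+$ and $\Omega^-=\R^{n+1}\setminus\overline{\Omega^+}$ are NTA domains. Let $\omega^\pm$ be their harmonic measures and $N$ the outer unit normal of $\Omega^+$. The following are equivalent:
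\begin{itemize}
\item[(a)] $\omega^+\ll\omega^-\ll\omega^+$ and $\log\frac{d\omega^-}{d\omega^+}\in\vmo(\omega^+)$.
\item[(b)] $\Omega^\pm$ have joint big pieces of chord-arc subdomains and, uniformly for the balls $B$ centered in $\partial\Omega^+$,
\begin{equation}\label{eqNB}
\lim_{r(B)\to0}\frac1{\omega^+(B)}\int_B|N-N_B|\,d\omega^+=0,
\end{equation}
where $N_B$ is the outer normal of the best approximating hyperplane in $B$.
\item[(c)] $\Omega^+$ is chord-arc and $N\in\vmo(\HH^n|_{\partial\Omega^+})$.
\end{itemize}
If they hold, then $\Omega^+$ is vanishing Reifenberg flat.
\end{theoremb}

Tolsa \cite{To24} showed that \eqref{eqNB} cannot be replaced by $N\in\vmo(\omega^+)$. His example is a snowflake whose harmonic measure lives on vertical segments. So harmonic measure may be rectifiable, and even see a constant normal, while the boundary is far from regular.

It is natural to ask whether the second domain in these theorems is needed, or whether one can obtain the same information by changing the operator. Let $\PP$ be the set of positive definite symmetric matrices of order $n+1$. For $A\in\PP$, let $\omega_A$ be the elliptic measure of $L_A=\operatorname{div}A\nabla$ in $\Omega$, and put $\omega=\omega_{\Id}$. Thus $\omega_A(E)$ is the harmonic measure of $A^{-1/2}E$ in $A^{-1/2}\Omega$, and we are asking where the null sets of harmonic measure are preserved by linear maps.

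Denote by $\KK$ the set of \emph{cone points}, the boundary points which are vertices of an open truncated cone contained in $\Omega$. It is covered by countably many Lipschitz graphs. If $\Omega$ is NTA, then every $\omega_A$ is mutually absolutely continuous with $\HH^n$ on $\KK$ (see \cite{Mc} and \cite{AAM}). Our main result describes the rest of the boundary.

\begin{theorem}\label{teo1}
Let $\Omega\subset\R^{n+1}$ be a bounded NTA domain and let $\sigma$ be any finite Borel measure on $\partial\Omega\setminus\KK$. Then $\omega_A\perp\sigma$ for Lebesgue almost every $A\in\PP$. In particular, for almost every $A$, the measures $\omega$ and $\omega_A$ are mutually singular on $\partial\Omega\setminus\KK$.
\end{theorem}

It follows that $\omega|_E$ is $n$-rectifiable if and only if $\omega|_E\ll\omega_A$ for a set of matrices $A$ of positive measure, in which case this holds for all $A$. The dichotomy resembles the one in the Besicovitch--Federer projection theorem, but it requires no assumption on dimension or density. The coefficients have to be restricted in some way, because there are operators with variable coefficients whose elliptic measure is comparable to Hausdorff measure on a fractal \cite{DM}, \cite{Pe}.

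In the plane there are no exceptional matrices apart from the obvious ones.

\begin{theorem}\label{teo2}
Let $\Omega\subset\R^2$ be a bounded quasidisk. If $A\in\PP$ is not a multiple of the identity, then $\omega$ and $\omega_A$ are mutually singular on $\partial\Omega\setminus\KK$.
\end{theorem}

Put $q_A(\xi)=A\xi\cdot\xi$. We call a family $\FF\subset\PP$ \emph{degenerate} if there is a two-dimensional subspace on which all the forms $q_A$, $A\in\FF$, are proportional. For example, $\{\Id\}\cup\{\Id+e_i\otimes e_i:1\le i\le n\}$ is non-degenerate, while for $n\ge2$ every pair is degenerate. Below, $\beta(x,r)$ is the flatness coefficient defined in \eqref{eqbeta}.

\begin{theorem}\label{teo3}
Let $\FF\subset\PP$ be finite and non-degenerate, and let $\Omega\subset\R^{n+1}$ be a bounded NTA domain. There is $\delta>0$, depending only on $\FF$ and the NTA constant, with the following property. If the measures $\omega_A$, $A\in\FF$, are mutually absolutely continuous on a Borel set $E\subset\partial\Omega$, and $\limsup_{r\to0}\beta(x,r)<\delta$ for all $x\in E$, then their restrictions to $E$ are $n$-rectifiable and vanish outside $\KK$.

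If $\FF$ is degenerate, there are counterexamples for every $\delta>0$, with uniform NTA constants.
\end{theorem}

In particular, exceptional matrices do occur in Theorem \ref{teo1} when $n\ge2$. In these dimensions we do not know if every non-degenerate family suffices without the flatness assumption, although some finite families do (Lemma \ref{lemfinite}). Our last result adds a one-sided condition to Theorem B.

\begin{theorem}\label{teo4}
Let $\FF$ be a finite non-degenerate family containing $\Id$. Under the assumptions of Theorem B, with $\delta$ small enough depending also on $\FF$, the conditions (a), (b), (c) are equivalent to:
\begin{itemize}
\item[(d)] For every $A\in\FF$, the elliptic measure $\omega_A$ of $\Omega^+$ satisfies $\omega^+\ll\omega_A\ll\omega^+$ and $\log\frac{d\omega_A}{d\omega^+}\in\vmo(\omega^+)$.
\end{itemize}
\end{theorem}

Thus, for the domain in \cite{To24}, $\log\frac{d\omega_A}{d\omega^+}$ is not in $\vmo(\omega^+)$ for any non-scalar $A$.

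Elliptic measures of the same domain are also compared in perturbation theory \cite{FKP}, where the operators are assumed to agree at the boundary in a suitable sense. The closest precedent that we know for our singularity statements is the example of Kaufman and Wu \cite{KW}, in which caloric and adjoint caloric measures are mutually singular.

In the two-phase problem a difference of the two Green functions becomes harmonic after blowing up, and the Alt--Caffarelli--Friedman formula is available. Here all the Green functions have the same support and both tools are lost. In Section \ref{secliou} we classify the blowups by continuing analytically in $A$. This gives an identity along lines, which forces the complement to be convex and then to be a half-space. In Section \ref{secsq} we show that, at flat scales, the second derivatives of the Green functions are controlled by the martingale differences of $d\omega_A/d\omega$. Rectifiability then follows from a criterion of Azzam, Tolsa, and Toro \cite{ATT}.

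\section{Preliminaries}\label{secprelim}

The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. The constants may depend on $n$, the NTA constant and the matrices involved. Any other dependence is shown by a subscript. We write $r(B)$ for the radius of a ball $B$, and $f_+=\max(f,0)$.

\subsection{Rectifiability}

A measure is \emph{$n$-rectifiable} if it is absolutely continuous with respect to $\HH^n$ restricted to a countable union of Lipschitz images of $\R^n$. The $\alpha$ numbers, introduced in \cite{To09}, are
$$\alpha_\mu(x,r)=\frac1{r\,\mu(B(x,r))}\,\inf_{c\ge0,\,P}\,\sup_\vphi\Big|\int\vphi\,d(\mu-c\,\HH^n|_P)\Big|,$$
where $P$ is a hyperplane and $\vphi$ is $1$-Lipschitz and supported in $B(x,r)$.

\begin{theorem}[\cite{ATT}]\label{teoATT}
If $\mu$ is a doubling Radon measure and $\int_0^1\alpha_\mu(x,r)^2\frac{dr}r<\infty$ at every point of a Borel set $E$, then $\mu|_E$ is $n$-rectifiable.
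\end{theorem}

\subsection{NTA domains and flatness}

A domain is \emph{NTA} if it satisfies the interior and exterior corkscrew conditions and the Harnack chain condition \cite{JK}. Fix a pole $p\in\Omega$, and let $u_A$ be the Green function of $L_A$, extended by zero, so that $L_Au_A=\omega_A$ away from $p$. By \cite{JK} and a linear change of variables, $\omega_A$ is doubling with support $\partial\Omega$, the boundary Harnack principle and the scale invariant boundary H\"older estimate hold, and
\begin{equation}\label{eqgreen}
\sup_Bu_A\approx r(B)^{1-n}\,\omega_A(B)
\end{equation}
for small balls $B$ centered in $\partial\Omega$. The map $A\mapsto\omega_A$ is weakly continuous.

For $x\in\partial\Omega$ we set
\begin{equation}\label{eqbeta}
\beta(x,r)=\frac1r\inf_P\max\Big\{\sup_{\partial\Omega\cap B(x,r)}\dist(\cdot,P),\ \sup_{P\cap B(x,r)}\dist(\cdot,\partial\Omega)\Big\}.
\end{equation}
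An NTA domain is \emph{$\delta$-Reifenberg flat} if $\sup_x\beta(x,r)<\delta$ for all small $r$, and \emph{vanishing Reifenberg flat} if this supremum tends to $0$ with $r$. It is \emph{chord-arc} if its boundary is $n$-Ahlfors regular. The domains $\Omega^\pm$ have \emph{joint big pieces of chord-arc subdomains} if, for every ball $B$ centered in $\partial\Omega^+$ with $r(B)\le\operatorname{diam}\partial\Omega^+$, there are chord-arc domains $\Omega_B^\pm\subset\Omega^\pm$, with uniform constants, such that $\HH^n(B\cap\partial\Omega_B^+\cap\partial\Omega_B^-)\gtrsim r(B)^n$. By \cite[Theorem 6.4]{Az}, when both $\Omega^\pm$ are NTA it suffices that a graph of Lipschitz constant $1$ meets $B\cap\partial\Omega^+$ in a set of $\HH^n$ measure $\gtrsim r(B)^n$.

A function is in $\vmo(\mu)$ if its $\mu$-mean oscillation on balls centered in $\supp\mu$ tends to $0$ uniformly with the radius.

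\subsection{Blowups}\label{secblow}

A \emph{global} NTA domain is a domain with unbounded boundary which satisfies the NTA conditions at all scales. We use the following facts from \cite{KT99} and \cite{KT06}. Up to a constant factor, such a domain carries a unique positive $L_A$-harmonic function $U_A$ vanishing continuously on the boundary. We extend it by zero and put $\mu_A=L_AU_A$. This is a doubling measure whose support is the boundary, and \eqref{eqgreen} holds at all scales. If one magnifies uniformly NTA domains around boundary points, so that the poles and the NTA scales tend to infinity, then a subsequence converges locally in Hausdorff distance to a global NTA domain. The normalized Green functions converge locally uniformly to $U_A$, and the normalized elliptic measures converge weakly to $\mu_A$. The same compactness holds for global domains.

Given $\cA\subset\PP$, we say that a global NTA domain is \emph{$\cA$-invariant} if the measures $\mu_A$, $A\in\cA$, are constant multiples of one another. Suppose that $\FF$ is finite and that the measures $\omega_A$, $A\in\FF$, are mutually absolutely continuous on $E$. By the differentiation theorem, all the blowups of $\Omega$ at almost every point of $E$ are $\FF$-invariant.

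Suppose now that $\omega_A|_E$ is $n$-rectifiable. At $\omega_A$-a.e.\ $x\in E$ the tangent measures of $\omega_A$ are supported on a fixed hyperplane. Hence $\partial\Omega$ has a tangent plane at $x$ and the blowup of $\Omega$ is a half-space. In particular,
\begin{equation}\label{eqcone}
\omega_A(E\setminus\KK)=0.
\end{equation}
For $A=\Id$, the convergence of the Green functions also shows that $\nabla u_{\Id}$ has a nontangential limit at almost every such $x$, which is a negative multiple of $N(x)$.

\begin{lemma}\label{lemflat}
Given a finite $\FF\subset\PP$, $\Lambda>1$ and a small $\ve>0$, there is $\delta>0$ with the following property. If $x\in\partial\Omega$ and $\beta(x,s)\le\delta$ for $s\le r_0$, then for all small $r$, uniformly in $x$, there are a unit vector $\nu$ and numbers $\theta_A\approx r^{-n}\omega_A(B(x,r))$ such that, with $t(y)=(y-x)\cdot\nu$, in the ball $B(x,\Lambda r)$ we have
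$$\{t>\ve r\}\subset\Omega\subset\{t>-\ve r\}$$
and, for $A\in\FF$,
$$|u_A-\theta_At_+|\le\ve\theta_Ar,\qquad\int_{B(x,\Lambda r)}|\nabla(u_A-\theta_At_+)|\,dy\le\ve\theta_Ar^{n+1}.$$
\end{lemma}

\begin{proof}
We argue by compactness. When $\delta\to0$ and $r/r_0\to0$, any limit is a global NTA domain bounded by a hyperplane, and so $U_A=ct_+$. The gradients of the normalized Green functions converge locally uniformly away from the hyperplane, and they are locally bounded in $L^2$ by Caccioppoli's inequality. So they converge in $L^1_{loc}$.
\end{proof}

\section{Invariant domains are half-spaces}\label{secliou}

\subsection{The planar case}

Here we use a reflection argument that is familiar from the theory of quadrature domains \cite{AS}.

\begin{lemma}\label{lemplane}
Let $\Omega\subset\mathbb C$ be the image of the upper half-plane $\mathbb H$ under a quasiconformal map of $\mathbb C$. If $\Omega$ is $\{\Id,A\}$-invariant and $A$ is not scalar, then $\Omega$ is a half-plane.
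\end{lemma}

\begin{proof}
Write $Tz=A^{-1/2}z=az+b\bar z$, where $b\ne0$. Let $f:\mathbb H\to\Omega$ and $g:\mathbb H\to T\Omega$ be conformal maps fixing $\infty$. They extend quasiconformally to $\mathbb C$, so they are continuous on $\overline{\mathbb H}$ and grow polynomially. The measures $\mu_{\Id}$ and $\mu_A$ are the images of Lebesgue measure under $f$ and $T^{-1}\circ g$. Therefore $g^{-1}\circ T\circ f$ is affine on $\R$, and we may assume that it is the identity.

Then $\bar f=(g-af)/b$ on $\R$, and the right hand side is holomorphic in $\mathbb H$. By reflection, $f$ extends to an entire function of polynomial growth, which is a polynomial. If its degree were at least $2$, then $B(0,R)\setminus f(\mathbb H)$ would have area $o(R^2)$, contrary to the exterior corkscrew condition.
\end{proof}

\subsection{The general case}

We call $\cA\subset\PP$ a \emph{uniqueness set} if no non-zero real analytic function on $\PP$ vanishes on $\cA$. This is the case if $\overline{\cA}$ has positive Lebesgue measure.

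\begin{lemma}\label{lemliou}
If $\cA$ is a uniqueness set, then every $\cA$-invariant global NTA domain $\Omega\subset\R^{n+1}$ is a half-space.
\end{lemma}

\begin{proof}
Assume that $0\in\partial\Omega$, put $V=\R^{n+1}\setminus\overline\Omega$, and normalize so that $L_AU_A=\mu$ for all $A\in\cA$. Since $\mu$ is doubling, there is an integer $M$ such that $\mu(B(0,R))\lesssim R^M$ for $R\ge1$. Let $\DD$ be the space of functions in $C_c^\infty(V)$ whose moments of order at most $M$ vanish.

\smallskip
\emph{Step 1: an identity along lines.} Let $\Gamma_A$ be the fundamental solution of $L_A$ and let $\psi\in\DD$. By Taylor's formula, $|\nabla^l(\Gamma_A*\psi)(z)|\lesssim_\psi|z|^{-n-M-l}$ for large $z$. Let $\chi_R$ be a standard cutoff at scale $R$. For $A\in\cA$, \eqref{eqgreen} gives $U_A\lesssim R^{M+1-n}$ on its support, and so
$$\int\chi_R\,(\Gamma_A*\psi)\,d\mu=\int U_A\,L_A\big(\chi_R\,(\Gamma_A*\psi)\big)\,dz=\int U_A\psi\,dz+O(R^{-n}).$$
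As $U_A=0$ in $V$, we obtain $\int\Gamma_A*\psi\,d\mu=0$.

Up to a non-zero factor, $\Gamma_A(w)$ equals $(Sw\cdot w)^{(1-n)/2}$, or $\log(Sw\cdot w)$ if $n=1$, where $S=A^{-1}$. The decay estimate is locally uniform for complex symmetric $S$ with positive definite real part. So the last integral is real analytic in $A$, and it vanishes on all of $\PP$. Differentiating $l\ge1$ times in $S$ at $S=\Id$ produces the kernels $Y(w)|w|^{1-n-2l}$, where $Y$ is any product of $l$ quadratic forms. Hence, for every even polynomial $Y$,
$$\int\Big(\int Y\Big(\frac{y-z}{|y-z|}\Big)|y-z|^{1-n}\psi(y)\,dy\Big)d\mu(z)=0.$$
In polar coordinates around $z$, this says that
\begin{equation}\label{eqlines}
\int\Big(\int_{\mathbb S^n}\int_\R|s|\,\psi_e(z+se)\,ds\,de\Big)d\mu(z)=0
\end{equation}
for $\psi_e=Y(e)\psi$. For odd $Y$ the inner integral in \eqref{eqlines} vanishes by symmetry.

In fact, \eqref{eqlines} holds for every family $\psi_e\in\DD$ which depends smoothly on $e$ and is supported in a fixed compact subset of $V$. Indeed, for $\psi_e=Y(e)\psi$ the inner integral is at most $C\|Y\|_{C^{M+1}}\|\psi\|_\infty(1+|z|)^{-n-M}$. So we can expand a general family in spherical harmonics and integrate term by term.

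\smallskip
\emph{Step 2: $V$ is convex.} Let $y_1,y_2\in V$ be distinct and let $e_0$ be the direction of $y_2-y_1$. For $e$ close to $e_0$ put
$$\vphi_e(y)=\zeta_1\big(e\cdot(y-y_1)\big)\,\zeta_2\big(|\Pi_{e^\perp}(y-y_1)|^2\big).$$
Here $\Pi_{e^\perp}$ is the orthogonal projection, and $\zeta_1,\zeta_2\ge0$ are smooth, equal to $1$ near $[0,|y_2-y_1|]$ and $\{0\}$ respectively, and supported in small neighborhoods of these sets. Then $\partial_e^2\vphi_e$ is supported in two small balls contained in $V$. Choose $\rho_e$, smooth in $e$ and supported in a fixed closed ball in $V$, with the same moments as $\vphi_e$ up to order $M$. Let $a\ge0$ be a bump function on $\mathbb S^n$ concentrated near $e_0$, and set $\psi_e=a(e)\,\partial_e^2(\vphi_e-\rho_e)\in\DD$. We have
$$\int_\R|s|\,\psi_e(z+se)\,ds=2a(e)(\vphi_e-\rho_e)(z).$$
Since $\mu(V)=0$, \eqref{eqlines} gives $\iint a(e)\vphi_e\,d\mu\,de=0$. So the segment $[y_1,y_2]$ does not meet $\supp\mu=\partial\Omega$, and it is contained in $V$.

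\smallskip
\emph{Step 3: $V$ is a half-space.} The convex set $V$ contains corkscrew balls at arbitrarily large scales, so its recession cone has an interior point $e_0\in\mathbb S^n$. In coordinates $z=(z',t)$ with $e_0$ vertical, we have $V=\{t>g(z')\}$ with $g$ convex and Lipschitz.

Let $\psi\in\DD$. The lines which meet $\supp\psi$ and have direction $e$ close to $e_0$ intersect $\partial V$ within a bounded set. Thus $\iint|s|\,\psi(z+se)\,ds\,d\mu(z)$ is continuous in $e$ near $e_0$. By \eqref{eqlines}, applied to $a(e)\psi$, it vanishes there. If $m$ is the projection of $\mu$ onto $\R^n$, for $e=e_0$ we get
$$\iint(t-g(z'))\,\psi(z',t)\,dt\,dm(z')=0\qquad\text{for all }\psi\in\DD.$$
A distribution in $V$ which annihilates $\DD$ is a polynomial. Comparing the coefficients of $t$ and $1$, we see that both $m$ and $gm$ have polynomial densities. Therefore $g$ is a rational function. On a generic line it is a rational function of one variable with at most linear growth, so its asymptotic slopes at $+\infty$ and $-\infty$ agree. Being convex, it is affine on that line. By continuity, $g$ is affine.
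\end{proof}

\section{The estimate at flat scales}\label{secsq}

In this section $\FF=\{A_0,\dots,A_m\}$ is non-degenerate, and we write $L_j,q_j,\Gamma_j,u_j,\omega_j$ for the objects associated with $A_j$. We fix a compact set $F\subset\partial\Omega$ such that
\begin{equation}\label{eqF}
\beta(x,r)\le\delta\qquad\text{for all }x\in F,\ 0<r\le r_0.
\end{equation}

\subsection{The coefficients}

For each $k\ge k_0$ choose a maximal $2^{-k}$-separated subset of $F$, and let $\BB_k$ be the family of balls of radius $10\cdot2^{-k}$ centered at its points. Put $\BB=\bigcup_k\BB_k$. Each $\BB_k$ has bounded overlap.

We will choose a small number $\eta$ and then a large number $R$, both of them powers of $2$. For $B\in\BB$, we denote by $\ch(B)$ the family of the balls in $\BB$ of radius $\eta\,r(B)$ which meet $B$. Except in the first $\log_2R$ generations, we also choose $B^*\in\BB$ of radius $R\,r(B)$ whose center is within $r(B^*)/10$ of the center of $B$.

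Once $\eta$ and $R$ are fixed, we apply Lemma \ref{lemflat} with $\Lambda=10R$ and a very small $\ve$. This determines $\delta$ and $k_0$. The letter $\kappa$ stands for any quantity which tends to $0$ with $\ve$, for fixed $\eta$ and $R$. By that lemma, the densities $\omega_j(\cdot)/r(\cdot)^n$ of $B$, of $B^*$, and of the balls in $\ch(B)$ are comparable, and $\#\ch(B)\lesssim\eta^{-n}$, with constants independent of $\eta$ and $R$.

Write $\|v\|_B=\int_B\big(|\nabla v|+r(B)^{-1}|v|\big)\,dy$, and define
\begin{align*}
e_j(B)&=\frac1{r(B)\,\omega_j(B)}\,\inf_{\ell\text{ affine}}\|u_j-\ell_+\|_B,\\
H_j(B)&=\frac{r(B)^{n+1}}{\omega_j(B)}\,\sup\big\{|\nabla^2u_j(y)|:y\in3B\cap\Omega,\ \dist(y,\partial\Omega)\ge\tfrac15\eta\,r(B)\big\},\\
\gamma_j(B)&=\frac1{r(B)\,\omega_0(B)}\,\inf_{c>0}\,\sup_\vphi\Big|\int\vphi\,d(c\,\omega_j-\omega_0)\Big|,
\end{align*}
where $\vphi$ is $1$-Lipschitz and supported in $B$. Let $e,H,\gamma$ be the sums over $j$. By \eqref{eqgreen} and standard estimates, $e(B)\lesssim1$ and $H(B)\lesssim_\eta1$. For $B\in\BB$, Lemma \ref{lemflat} gives $e(B)\le\kappa$. So the infimum in $e_j(B)$ is attained, at a function $\ell$ which differs from $\theta_{A_j}t$ by at most $\kappa\theta_{A_j}r(B)$ in $B$.

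We set $\chi(B)=1$ if some point of $2B\cap\partial\Omega$ is at distance at least $\eta\,r(B)/10$ from $F$, and $\chi(B)=0$ otherwise. In the first case, the ball of radius $\eta\,r(B)/20$ around this point has measure $\gtrsim_\eta\omega_0(B)$, and its points are at distance $\approx_\eta r(B)$ from $F$. These balls have bounded overlap, and so
\begin{equation}\label{eqpor}
\sum_{B\in\BB}\chi(B)\,\omega_0(B)\lesssim_\eta1.
\end{equation}

\begin{lemma}\label{lemgamma}
Let $B_0$ be a ball and let $\lambda>0$, $K\ge1$. Let $\mathcal G$ be the family of the balls $B\in\BB$ contained in $B_0$ such that $K^{-1}\le\lambda\omega_j(B)/\omega_0(B)\le K$. Then
$$\sum_{B\in\mathcal G}\gamma_j(B)^2\,\omega_0(B)\lesssim_K|\lambda\omega_j-\omega_0|(CB_0).$$
\end{lemma}

\begin{proof}
Put $\varrho=\omega_0+\lambda\omega_j$ and $f=\lambda\,d\omega_j/d\varrho$, so that $0\le f\le1$. Each $B\in\mathcal G$ lies in a cube $Q$ of side $l(Q)\approx r(B)$ from one of $3^{n+1}$ fixed dyadic grids, and each cube is used a bounded number of times. Let $f_Q$ be the $\varrho$-mean of $f$ on $Q$, and let $\Delta_{Q'}f$ be the martingale differences with respect to $\varrho$. By doubling, $f_Q\approx_K1$ and $\varrho(Q)\approx_K\omega_0(B)$. Also $(f-f_Q)\varrho=(1-f_Q)\lambda\omega_j-f_Q\omega_0$.

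If $\vphi$ is $1$-Lipschitz and supported in $B$, then the cancellation of $\Delta_{Q'}f$ gives
$$\Big|\int\vphi\,(f-f_Q)\,d\varrho\Big|\lesssim\sum_{Q'\subset Q}l(Q')\,\varrho(Q')^{1/2}\,\|\Delta_{Q'}f\|_{L^2(\varrho)}.$$
By Cauchy--Schwarz,
$$\gamma_j(B)^2\,\omega_0(B)\lesssim_K\sum_{Q'\subset Q}\frac{l(Q')}{l(Q)}\,\|\Delta_{Q'}f\|_{L^2(\varrho)}^2.$$
Summing over $B$ and using orthogonality, we get the bound $C_K\int_{CB_0}|f-\frac12|^2\,d\varrho$. This suffices, since $|2f-1|\varrho=|\lambda\omega_j-\omega_0|$.
\end{proof}

\subsection{The Hessians control the coefficients $e$}

\begin{lemma}\label{lemeH}
For $B\in\BB$,
$$e(B)\le C\eta^{n+1}\sum_{B'\in\ch(B)}e(B')+C_\eta H(B)+C\chi(B).$$
\end{lemma}

\begin{proof}
We may assume that $\chi(B)=0$. Fix $j$, and normalize so that $B=B(0,1)$ and $u=u_j$ is $\kappa$-close to $t_+$, where $y=(y',t)$. Let $\ell$ be the affine Taylor polynomial of $u$ at $(0,1)$. It is $\kappa$-close to $t$. In the convex set $3B\cap\{t>\eta/4\}$ we have $\ell>0$ and
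\begin{equation}\label{eqtaylor}
|u-\ell|+|\nabla(u-\ell)|\lesssim H(B).
\end{equation}
In $B\cap\{t<-\eta/4\}$ both $u$ and $\ell_+$ vanish. Since $\chi(B)=0$, the remaining slab $B\cap\{|t|\le\eta/4\}$ is covered by the balls in $\ch(B)$.

Take $B'\in\ch(B)$ and a minimizer $\ell'$ for $e_j(B')$, so that $\|u-\ell'_+\|_{B'}\lesssim\eta^{n+1}e(B')$. The center of $B'$ satisfies $|t|\le\kappa$. Hence $B'\cap\{t>\eta/4\}$ contains a ball of radius $\approx\eta$, on which $\ell'>0$. Comparing $\ell$ and $\ell'$ with $u$ on this ball, and using the equivalence of norms on affine functions, we get
$$\|\ell-\ell'\|_{B'}\le C\eta^{n+1}e(B')+C_\eta H(B).$$
The signs of $\ell$ and $\ell'$ can differ in $B'$ only where $|\ell|\le\sup_{B'}|\ell-\ell'|$. As $|\nabla\ell|\approx1$, it follows that $\|\ell_+-\ell'_+\|_{B'}\lesssim\|\ell-\ell'\|_{B'}$. Thus
$$\|u-\ell_+\|_{B'}\le C\eta^{n+1}e(B')+C_\eta H(B).$$
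Summing over $B'$ and using \eqref{eqtaylor} again, we obtain the lemma.
\end{proof}

\subsection{The estimate of the Hessians}

Non-degeneracy is used only in the next lemma.

\begin{lemma}\label{lemjets}
Take any orthonormal coordinates $z=(z',t)$. Let $y=(y',s)$ with $s>0$, and let $G(z)=(\partial^a\Gamma_h)(y-z)$, where $|a|=2$ and $0\le h\le m$. There are functions $\Phi_0,\dots,\Phi_m$ in $\{t>-cs\}$ such that $L_j\Phi_j=0$,
\begin{equation}\label{eqPhi}
|\nabla^l\Phi_j(z)|\le C(s+|z-y|)^{-n-1-l}\qquad\text{for }l=0,1,2,
\end{equation}
and $G-\sum_j\Phi_j$ vanishes, together with its gradient, on $\{t=0\}$. The constants $c,C>0$ depend only on $\FF$.
\end{lemma}

\begin{proof}
For $\xi\in\R^n\setminus\{0\}$, let $\tau_j(\xi)$ be the root of $q_j(\xi,\tau)=0$ with positive imaginary part. It is smooth and positively homogeneous of degree $1$. We have $\tau_j(\xi)=\tau_0(\xi)$ exactly when $q_j$ and $q_0$ are proportional on the plane spanned by $(\xi,0)$ and $(0,1)$. So, by non-degeneracy and compactness,
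$$\sum_j|\tau_j(\xi)-\tau_0(\xi)|^2\approx|\xi|^2,$$
uniformly in the choice of coordinates. Define
$$c_j=\frac{(\overline{\tau_h}-\tau_0)\,\overline{(\tau_j-\tau_0)}}{\sum_l|\tau_l-\tau_0|^2}\quad(j\ge1),\qquad c_0=1-\sum_{j\ge1}c_j.$$
These symbols are smooth and homogeneous of degree $0$, and they satisfy $\sum c_j=1$ and $\sum c_j\tau_j=\overline{\tau_h}$.

For $t>0$, the Fourier transform of $\Gamma_h(\cdot,t)$ is a constant multiple of $e^{i\tau_ht}/\operatorname{Im}\tau_h$ away from $\xi=0$. Consequently, for $t<s$,
$$G(z)=\int_{\R^n}b(\xi)\exp\big(i\xi\cdot(z'-y')+i\overline{\tau_h}\,t-i\overline{\tau_h}\,s\big)\,d\xi,$$
with $b$ smooth away from $0$ and homogeneous of degree $1$. We set
$$\Phi_j(z)=\int_{\R^n}c_j(\xi)\,b(\xi)\exp\big(i\xi\cdot(z'-y')+i\tau_j\,t-i\overline{\tau_h}\,s\big)\,d\xi.$$
If $t>-cs$, the modulus of the last exponential is at most $e^{-c(s+|t|)|\xi|}$. So $L_j\Phi_j=0$ there, and \eqref{eqPhi} follows by splitting the integral smoothly into dyadic annuli and integrating by parts. The two identities for the $c_j$ give the assertion on $\{t=0\}$.
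\end{proof}

\begin{lemma}\label{lemHe}
Whenever $B^*$ is defined,
$$H(B)\le\Big(\frac{C_\eta}R+\kappa\Big)e(B^*)+C_{\eta,R}\,\gamma(B^*).$$
\end{lemma}

\begin{proof}
Write $e=e(B^*)$ and $\gamma=\gamma(B^*)$. We may assume that $\gamma$ is small. Normalize so that $r(B)=1$ and $\omega_0(B^*)=R^n$. Multiplying each pair $u_j,\omega_j$ by a constant, which does not change $e_j$ or $H_j$, we can arrange that
\begin{equation}\label{eqclose}
\Big|\int\vphi\,d(\omega_j-\omega_0)\Big|\lesssim\gamma R^{n+1}\|\nabla\vphi\|_\infty
\end{equation}
for every Lipschitz $\vphi$ supported in $B^*$. In particular, $\omega_j(B^*)\approx R^n$ and $\omega_j(B)\approx1$.

First we show that a single flat measure serves for all $j$. Let $\ell_j$ be a minimizer for $e_j(B^*)$, with zero set $P_j$ and unit normal $\nu_j=\nabla\ell_j/|\nabla\ell_j|$. The planes $P_j$ pass within $\kappa$ of the center of $B$, and $|\nu_j-\nu_0|\le\kappa$. Put
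$$\lambda_j=L_j(\ell_j)_+=q_j(\nu_j)\,|\nabla\ell_j|\,\HH^n|_{P_j}.$$
An integration by parts and \eqref{eqclose} yield
$$\Big|\int\vphi\,d(\lambda_j-\lambda_0)\Big|\lesssim(e+\gamma)R^{n+1}\|\nabla\vphi\|_\infty.$$
Take for $\vphi$ the product of $\dist(\cdot,P_0)$ and a bump function adapted to $B^*$. This shows that $P_j$ is within $C(e+\gamma)R$ of $P_0$ in $B^*$. Taking next the bump function itself, we find that the densities of $\lambda_j$ and $\lambda_0$ differ by at most $C(e+\gamma)$. Choose coordinates with $P_0=\{t=0\}$ and $\nu_0=(0,1)$, and set
$$v_j=u_j-\frac{q_0(\nu_0)}{q_j(\nu_0)}\,(\ell_0)_+.$$
We have shown that, in $B^*$,
\begin{equation}\label{eqv}
L_jv_j=\omega_j-\lambda_0,\qquad\int_{B^*}|v_j|\lesssim(e+\gamma)R^{n+2},\qquad\int_{B^*}|\nabla v_0|\le eR^{n+1}.
\end{equation}
Moreover, in $B^*$ these measures are supported in $\{|t|\le\kappa\}$, and $v_j=0$ for $t<-\kappa$.

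Now let $y=(y',s)$ be a point as in the definition of $H(B)$, so that $\eta/6\le s\le4$. Let $G$ and $\Phi_j$ be as in Lemma \ref{lemjets}. Take a standard cutoff $\phi$ which equals $1$ in $\frac R4B$ and is supported in $\frac R2B\subset B^*$. The terms of $L_h(\phi G)$ and $L_j(\phi\Phi_j)$ in which a derivative falls on $\phi$ are $O(R^{-n-3})$. Hence, by \eqref{eqv},
\begin{align*}
\int\phi\,G\,d(\omega_h-\lambda_0)&=\partial^au_h(y)+O\big((e+\gamma)/R\big),\\
\int\phi\,\Phi_j\,d(\omega_j-\lambda_0)&=O\big((e+\gamma)/R\big).
\end{align*}
In the second line we used that $\Phi_j$ is defined and $L_j$-harmonic near $B^*\cap\supp v_j$.

We can insert in these integrals a cutoff $\zeta(t)$, equal to $1$ for $|t|\le c'\eta$ and vanishing for $|t|\ge2c'\eta$, without changing them. If $c'$ is small, the integrands become smooth functions with $C^2$ norm at most $C_\eta$. By \eqref{eqclose} we may then replace every $\omega_j$ by $\omega_0$. Subtracting,
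$$|\partial^au_h(y)|\le\Big|\int\Theta\,d(\omega_0-\lambda_0)\Big|+\frac{C_\eta}R\,e+C_{\eta,R}\,\gamma,\qquad\Theta=\phi\,\zeta\Big(G-\sum_j\Phi_j\Big).$$
By Lemma \ref{lemjets}, $|\Theta|\le C_\eta t^2$ and $|\nabla\Theta|\le C_\eta|t|$. Let $\widetilde\Theta$ be the product of $\Theta$ and a standard cutoff in $t$ which equals $1$ for $|t|\le\kappa$ and vanishes for $|t|\ge2\kappa$. Then $|\nabla\widetilde\Theta|\le C_\eta\kappa$, and
$$\Big|\int\Theta\,d(\omega_0-\lambda_0)\Big|=\Big|\int A_0\nabla v_0\cdot\nabla\widetilde\Theta\,dz\Big|\le C_\eta\,\kappa\,R^{n+1}e.$$
This proves the lemma.
\end{proof}

\subsection{The recursive inequality}

We combine Lemmas \ref{lemeH} and \ref{lemHe}. Given $\eta$, we choose $R$ large and then $\ve$ small, and we obtain
\begin{equation}\label{eqrec}
e(B)\le C_0\eta\Big(\eta^n\sum_{B'\in\ch(B)}e(B')+e(B^*)\Big)+C_\eta\big(\gamma(B^*)+\chi(B)\big).
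\end{equation}
Since $\#\ch(B)\lesssim\eta^{-n}$ and $\omega_0(B')\approx\eta^n\omega_0(B)$, Cauchy--Schwarz gives
\begin{equation}\label{eqrec2}
\begin{split}
e(B)^2\omega_0(B)\le{}&C_1\eta^2\Big(\sum_{B'\in\ch(B)}e(B')^2\omega_0(B')+e(B^*)^2\omega_0(B)\Big)\\
&+C_\eta\big(\gamma(B^*)^2+\chi(B)\big)\omega_0(B).
\end{split}
\end{equation}
The constants $C_0$ and $C_1$ do not depend on $\eta$. When summing \eqref{eqrec2} we will use two facts, whose constants are also independent of $\eta$ and $R$: each $B'$ belongs to $\ch(B)$ for boundedly many $B$, and
$$\sum_{B:\,B^*=\widehat B}\omega_0(B)\lesssim\omega_0(\widehat B).$$
We fix $\eta$ small enough for the absorption arguments below. This fixes $\delta$ in terms of $\FF$ and the NTA constant.

\section{The common part of the elliptic measures is rectifiable}

\begin{proof}[Proof of Theorem \ref{teo3}]
By the differentiation theorem, almost all of $E$ is covered by countably many compact sets $F\subset E$, each of which satisfies \eqref{eqF} and
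$$K^{-1}\le\frac{\omega_j(B(x,r))}{\omega_0(B(x,r))}\le K\qquad\text{for }x\in F,\ r\le r_0,\ 0\le j\le m,$$
for some $K$ and $r_0$. Fix such a set. By Lemma \ref{lemgamma}, $\sum_{B\in\BB}\gamma(B)^2\omega_0(B)<\infty$. Put
$$S_l=\sum_{k=k_0}^l\sum_{B\in\BB_k}e(B)^2\omega_0(B).$$
Each generation contributes at most a constant. We sum \eqref{eqrec2}, using this trivial bound for the first $\log_2R$ generations and for the $\log_2(1/\eta)$ generations after the $l$-th. Together with \eqref{eqpor}, this gives $S_l\le C\eta^2S_l+C_F$, with $C_F$ independent of $l$. Hence $\sup_lS_l<\infty$.

If $x\in F$ and $r$ is small, then $B(x,r)$ is contained in some $B\in\BB$ of comparable radius. Since $L_0\ell_+$ is a multiple of $\HH^n$ on a hyperplane, an integration by parts gives $\alpha_{\omega_0}(x,r)\lesssim e_0(B)$. Therefore
$$\int_F\int_0^1\alpha_{\omega_0}(x,r)^2\,\frac{dr}r\,d\omega_0(x)<\infty.$$
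The first assertion follows from Theorem \ref{teoATT} and \eqref{eqcone}.

Suppose now that the forms $q_j$ are proportional on a two-dimensional subspace. Choose linear coordinates $(y_1,y_2,y'')$ such that the gradients of $y_1,y_2$ form a $q_0$-orthonormal basis of it. On functions of $(y_1,y_2)$, every $L_j$ acts as a multiple of the Laplacian. Let $W\subset\R^2$ be a von Koch snowflake with a small angle, built on a regular polygon with many sides. Its boundary has no tangents, so its cone points have zero harmonic measure. Let $\Omega=W\times(-1,1)^{n-1}$ and $E=\partial W\times(-\frac12,\frac12)^{n-1}$. This domain is NTA, and it is as flat as we wish at the points of $E$. By the boundary Harnack principle, near $E$ each $u_j$ is comparable to the Green function of $W$. By \eqref{eqgreen}, on $E$ each $\omega_j$ is comparable to the product of the harmonic measure of $W$ and Lebesgue measure. Cone points of $\Omega$ in $E$ project onto cone points of $W$, and so $\omega_j(E\cap\KK)=0<\omega_j(E)$.
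\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
Suppose that $\omega$ and $\omega_A$ are mutually absolutely continuous on $E$. At almost every $x\in E$ the blowups of $\Omega$ are $\{\Id,A\}$-invariant quasiconformal images of a half-plane. By Lemma \ref{lemplane} they are half-planes, and so $\beta(x,r)\to0$. The pair $\{\Id,A\}$ is non-degenerate, and Theorem \ref{teo3} gives $\omega(E\setminus\KK)=0$.
\end{proof}

\begin{lemma}\label{lemfinite}
Given an NTA constant, every uniqueness set $\cA$ contains a finite family $\FF$ with the following property. If $\Omega$ is a bounded NTA domain with that constant, and the measures $\omega_A$, $A\in\FF$, are mutually absolutely continuous on $E$, then they vanish on $E\setminus\KK$.
\end{lemma}

\begin{proof}
No non-zero linear function vanishes on $\cA$. So $\cA$ contains a basis $\FF_0$ of the symmetric matrices, which is a non-degenerate family. Let $\delta$ be the constant given by Theorem \ref{teo3} for $\FF_0$. Take finite sets $\FF_0\subset\FF_1\subset\dots\subset\cA$ whose union $\cA'$ is dense in $\cA$, and hence is a uniqueness set.

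For some $k$, every $\FF_k$-invariant global NTA domain with the given constant satisfies $\beta(x,2)\le\delta/10$ at all its boundary points. Otherwise, a sequence of translated counterexamples would converge to an $\cA'$-invariant domain, which is a half-space by Lemma \ref{lemliou}, and this is impossible. Let $\FF=\FF_k$. At almost every $x\in E$ all the blowups are $\FF$-invariant, so $\limsup_{r\to0}\beta(x,r)<\delta$. We conclude by Theorem \ref{teo3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Consider the Borel function on $\supp\sigma\times\PP$ given by
$$h(x,A)=\liminf_{k\to\infty}\frac{\omega_A(B(x,2^{-k}))}{\sigma(B(x,2^{-k}))}.$$
For each $A$, it is the density with respect to $\sigma$ of the absolutely continuous part of $\omega_A$. Let $\pi$ be a probability measure on $\PP$ equivalent to Lebesgue measure, and put
$$\cA_x=\{A:h(x,A)>0\},\qquad X=\{x:\pi(\cA_x)>0\}.$$
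By Fubini's theorem it suffices to show that $\sigma(X)=0$.

Choose a sequence of independent random matrices with law $\pi$. For each $x\in X$, almost surely the closure of the set of terms lying in $\cA_x$ contains $\supp(\pi|_{\cA_x})$, so these terms form a uniqueness set. By Fubini's theorem again, we can fix one sequence for which this holds at $\sigma$-a.e.\ $x\in X$. Then almost all of $X$ is covered by the sets
$$E_\FF=\{x:h(x,A)>0\text{ for all }A\in\FF\},$$
where $\FF$ ranges over the countably many finite subsets of the sequence which have the property in Lemma \ref{lemfinite}. After removing a $\sigma$-null set, the measures $\sigma$ and $\omega_A$, $A\in\FF$, are mutually absolutely continuous on $E_\FF$. Hence $\sigma(E_\FF)=\sigma(E_\FF\setminus\KK)=0$.
\end{proof}

\section{The one-sided VMO condition is equivalent to the two-phase condition}

In this section we prove Theorem \ref{teo4}. We write $\Omega=\Omega^+$, $\omega=\omega^+$, $A_0=\Id$, and $u=u_0$.

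Assume first that (c) holds. Every linear image of $\Omega$ is again a vanishing Reifenberg flat chord-arc domain with normal in VMO. By the theorem of Kenig and Toro \cite{KT97}, the logarithm of its Poisson kernel is in VMO. The surface Jacobian of a linear map is a smooth positive function of $N$. So $\log\frac{d\omega_A}{d\HH^n}\in\vmo(\HH^n|_{\partial\Omega})$ for every $A$. This space coincides with $\vmo(\omega)$, because $\omega$ is an $A_\infty$ weight, and (d) follows.

From now on we assume (d), and we will prove (b). We apply Section \ref{secsq} with $F=\partial\Omega$, so that $\chi\equiv0$. Below, $B_0$ is a ball centered in $\partial\Omega$, and $o(1)$ denotes a quantity which tends to $0$ with $r(B_0)$, uniformly in the center. By Lemma \ref{lemflat} and interior estimates, near the boundary we have $|\nabla u(y)|\approx u(y)/\dist(y,\partial\Omega)$, and $\nabla u(y)$ makes a small angle with $y-x$ whenever $x$ is a nearest boundary point to $y$.

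\begin{lemma}\label{lemcarl}
We have $e(B_0)=o(1)$ and
\begin{equation}\label{eqcarl}
\int_{B_0\cap\Omega}\frac{|\nabla^2u|^2}{|\nabla u|^2}\,u\,dy=o(1)\,\omega(B_0).
\end{equation}
\end{lemma}

\begin{proof}
By the John--Nirenberg inequality, for each $j$ there is $\lambda>0$ such that $|\lambda\omega_j-\omega|(CB_0)=o(1)\omega(B_0)$. By the maximal theorem, outside a subset of $B_0$ of measure $o(1)\omega(B_0)$, all the balls $B\in\BB$ with $x\in B\subset B_0$ satisfy $\frac12\le\lambda\omega_j(B)/\omega(B)\le2$. So Lemma \ref{lemgamma} and Chebyshev's inequality show that $\sum_{x\in B\subset B_0}\gamma(B)^2=o(1)$ for all $x\in B_0$ outside a set of measure $o(1)\omega(B_0)$. This holds for every small $B_0$. The John--Nirenberg lemma for Carleson sequences (see \cite[Part IV, Chapter 1]{DS}; the proof applies to the dyadic cubes of any doubling measure) then gives
$$\sum_{B\in\BB:\,B\subset B_0}\gamma(B)^2\omega(B)=o(1)\,\omega(B_0).$$

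In particular, $\gamma(B)\to0$ uniformly as $r(B)\to0$. By \eqref{eqrec}, the number $e_*=\limsup_{k}\sup_{B\in\BB_k}e(B)$ satisfies $e_*\le C\eta\,e_*$. Hence $e_*=0$, which is the first assertion.

For fixed $r$ and $l$, let $S$ be the supremum, over all $B_0$ with $r(B_0)\le r$, of
$$\frac1{\omega(B_0)}\sum_{k\le l}\ \sum_{B\in\BB_k:\,B\subset B_0}e(B)^2\omega(B).$$
This is finite. Sum \eqref{eqrec2} over these balls $B$. On the right hand side, the balls of generation at most $l$ and radius at most $r(B_0)/2$ are contained in boundedly many balls of radius $r(B_0)$ centered in $\partial\Omega$. The others belong to boundedly many generations, each of which contributes $o(1)\omega(B_0)$. Thus $S\le C\eta^2S+o(1)$ as $r\to0$, uniformly in $l$. By Lemma \ref{lemHe}, we deduce that
$$\sum_{B\in\BB:\,B\subset B_0}H(B)^2\omega(B)=o(1)\,\omega(B_0).$$
Every $y\in\Omega$ near the boundary lies in the region defining $H(B)$ for some $B\in\BB$ with $r(B)\approx\dist(y,\partial\Omega)$. The integral in \eqref{eqcarl} over that region is at most $CH(B)^2\omega(B)$, and the lemma follows.
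\end{proof}

Let $a(B_0)$ be the gradient of a minimizer for $e_0(2B_0)$, so that $|a(B_0)|\approx\omega(B_0)/r(B_0)^n$. By the first assertion of the lemma, every limit of $\Omega$ as in Section \ref{secblow} is a half-space. Hence $\Omega$ is vanishing Reifenberg flat, and
\begin{equation}\label{eqa}
a(B_0)/|a(B_0)|=-N_{B_0}+o(1).
\end{equation}
By Theorem \ref{teo3}, $\omega$ is $n$-rectifiable. So at $\omega$-a.e.\ $x$ the nontangential limit $\nabla u(x)$ exists and is a negative multiple of $N(x)$.

\begin{lemma}\label{lemgrad}
For each fixed small $\tau>0$, the set
$$Z(B_0)=\big\{x\in B_0\cap\partial\Omega:|\nabla u(x)-a(B_0)|>\tau|a(B_0)|\big\}$$
satisfies $\omega(Z(B_0))=o(1)\,\omega(B_0)$.
\end{lemma}

\begin{proof}
Write $a=a(B_0)$ and $r=r(B_0)$. Let $\Psi:\R^{n+1}\to[0,1]$ be a standard smooth function which vanishes in $B(a,\tau|a|/2)$ and equals $1$ outside $B(a,\tau|a|)$. Let $\vphi\ge0$ be a standard cutoff, equal to $1$ in $B_0$ and supported in $2B_0$, and put $f=\vphi\,\Psi(\nabla u)$. Since $\nabla u$ is harmonic, in $2B_0\cap\Omega$ we have
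$$|\Delta f|\lesssim_\tau\frac{|\nabla^2u|^2}{|\nabla u|^2}+r^{-2}\,\mathbf 1_{\{|\nabla u-a|>\tau|a|/2\}}.$$
It follows that $\int_\Omega u\,|\Delta f|\,dy=o(1)\omega(B_0)$. For the first term this is \eqref{eqcarl}. For the second we use $e_0(2B_0)=o(1)$: where the minimizer is positive, the set $\{|\nabla u-a|>\tau|a|/2\}$ has volume $o(1)r^{n+1}$, and where it is negative, the integral of $u$ is $o(1)|a|r^{n+2}$. By Green's formula, uniformly for $s>0$,
\begin{equation}\label{eqlevel}
\int_{\{u=s\}}f\,|\nabla u|\,d\HH^n=\int_{\{u>s\}}(u-s)\,\Delta f\,dy=o(1)\,\omega(B_0).
\end{equation}

Near the boundary, $\dist(\cdot,\partial\Omega)$ decreases at rate at least $1/2$ along the unit speed trajectories of $-\nabla u$. So these trajectories converge nontangentially to boundary points. The flow carries the measures $|\nabla u|\,\HH^n|_{\{u=s\}}$ to one another, and these converge weakly to $\omega$ as $s\to0$. Hence the endpoints are distributed according to $\omega$. Letting $s\to0$ in \eqref{eqlevel}, by dominated convergence we get $\int\vphi\,\Psi(\nabla u)\,d\omega=o(1)\omega(B_0)$.
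\end{proof}

Since $\tau$ is arbitrary, Lemma \ref{lemgrad} and \eqref{eqa} imply \eqref{eqNB}. It remains to find the big pieces, and it suffices to do so for small balls. Fix a small $\tau$, and let $Y$ be the set of points $x\in B_0\cap\partial\Omega$ such that
$$\omega\big(Z(3B_0)\cap B(x,s)\big)\le\tfrac14\,\omega(B(x,s))\qquad\text{for all }s\le2r(B_0).$$
By Lemma \ref{lemgrad} and the maximal theorem, $\omega(Y)\ge\frac12\omega(B_0)$ if $B_0$ is small. For $x\in Y$ and $s\le2r(B_0)$, the sets $Z(3B_0)$ and $Z(B(x,s))$ together cover at most half of the measure of $B(x,s)$. Therefore
$$|a(B(x,s))-a(3B_0)|\lesssim\tau\,|a(3B_0)|.$$
By \eqref{eqa}, the approximating hyperplanes of all these balls make an angle at most $C\tau$ with a fixed hyperplane. So $Y$ is contained in a graph of Lipschitz constant $1$. We also get $\omega(B(x,s))\lesssim|a(3B_0)|\,s^n$ for these balls, and thus
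$$\HH^n(Y)\gtrsim\frac{\omega(Y)}{|a(3B_0)|}\gtrsim r(B_0)^n.$$
By the result of Azzam recalled in Section \ref{secprelim}, $\Omega^+$ and $\Omega^-$ have joint big pieces of chord-arc subdomains. This proves (b), and Theorem \ref{teo4} follows.

\end{document}
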